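# The accuracy of depth estimators in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Halfspace depth estimators of location and scatter have error $O(\varepsilon)$ under an $\varepsilon$ fraction of outliers, in every dimension, but no polynomial-time algorithm for them is known. We obtain this error in polynomial time. For a Gaussian with unknown mean and covariance, our estimator attains the minimax total variation rate $\varepsilon+d/\sqrt n$, with no logarithmic factor. This solves an open problem of Diakonikolas, Kamath, Kane, Li, Moitra and Stewart. The same bound holds for the location and shape of an elliptical law, without moment or conditioning assumptions. The estimators are affine equivariant and do not need to know $\varepsilon$. The method also gives error $O(\varepsilon)$ for well-conditioned exponential families.

## 1. Introduction

Paindaveine and Van Bever [PVB] study the scatter halfspace depth of a matrix $\Gamma$ with respect to a law $P$ with centre $\mu$:
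$$HD_P(\Gamma)=\inf_{|v|=1}\min\Big\{P\big(|v^\top(X-\mu)|\le\sqrt{v^\top\Gamma v}\big),\ P\big(|v^\top(X-\mu)|\ge\sqrt{v^\top\Gamma v}\big)\Big\}.$$
They stress that computation is key to applications, and that finding a deepest matrix is nontrivial even in dimension two or three. We ask whether the robustness of the deepest matrix can be obtained in polynomial time.

An **$\varepsilon$-contaminated sample** of size $n$ from $P$ consists of $m\ge(1-\varepsilon)n$ independent draws from $P$, the *inliers*, and $n-m$ further points. An adversary chooses these points and the order of the list after seeing the inliers. Huber's model $(1-\varepsilon)P+\varepsilon P'$ reduces to this one by conditioning on which points are outliers. With probability $1-\delta$, this increases $\varepsilon$ by at most $\sqrt{\log(1/\delta)/n}$.

### Previous results

- Chen, Gao and Ren [CGR] proved that the deepest matrix has operator norm error $O(\varepsilon+\sqrt{d/n})$ at Gaussian and regular elliptical laws. Known algorithms that provably find it take exponential time.
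- For Gaussians, polynomial time gives total variation error $O(\varepsilon\log(1/\varepsilon))$ [DKK16, DKK18]. Error $O(\varepsilon)$ was known in polynomial time when the covariance is known [DKK18, DKPP].
- For unknown covariance, [DKK18] obtains $O(\varepsilon)$ in time $\mathrm{poly}(n,(1/\varepsilon)^{O(\log^4(1/\varepsilon))})$. It poses polynomial time as an open problem that "seems to require fundamentally new ideas".
- For elliptical shape, Novikov [N] obtains relative Frobenius error $O(\varepsilon\log(1/\varepsilon))$ in polynomial time. He assumes $n\gtrsim d^2\log^5d/\varepsilon^2$, $\varepsilon\gtrsim\log d/\sqrt d$, and effective rank $\gtrsim\log d$. For location, see [NST].
- For well-conditioned exponential families, [DKSS] obtains $O(\varepsilon\log(1/\varepsilon))$.

The bounds with a logarithm also allow the adversary to delete inliers. In that stronger model, statistical query lower bounds indicate that $O(\varepsilon)$ cannot be reached in polynomial time [DKS].

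### New results

Let $d\ge2$, $0<\delta\le1/2$, and
$$\eta=\varepsilon+\sqrt{\frac{d^2+\log(1/\delta)}{n}}.$$
Constants $c,C>0$ are absolute unless indicated otherwise. The algorithms are randomized, and none is given $\varepsilon$ or $\delta$.

**Theorem 1 (Gaussians).** There is an affine equivariant algorithm, running in time $\mathrm{poly}(n,d)$, with the following guarantee. From an $\varepsilon$-contaminated sample of any nondegenerate $N(\mu,\Gamma)$, it returns $\hat\mu,\hat\Gamma$ such that, with probability at least $1-\delta$,
$$d_{TV}\big(N(\hat\mu,\hat\Gamma),N(\mu,\Gamma)\big)\le C\eta .$$

The rate $\min(1,\varepsilon+d/\sqrt n)$ is minimax optimal even with unlimited computation. The term $\varepsilon$ is necessary by the two-point argument of [CGR], and the term $d/\sqrt n$ by [DMR].

An *elliptical* law is the law of $X=\mu+\Sigma^{1/2}Z$, where $\Sigma\succ0$ and $Z$ is rotation invariant and almost surely nonzero. As in [PVB], we normalize $|Z_1|$ to have median 1. The *shape* is $V=\Sigma/(\det\Sigma)^{1/d}$. The geodesic distance between shapes is $d_g(V,V')=\|\log(V^{-1/2}V'V^{-1/2})\|_F$.

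**Theorem 2 (elliptical laws).** There is an affine equivariant algorithm, running in time $\mathrm{poly}(n,d)$, that returns $\hat\mu$ and $\hat\Sigma$, the latter with shape $\hat V$. For an $\varepsilon$-contaminated sample of any elliptical law $P$, if $\eta\le c$, then with probability at least $1-\delta$:

1. $d_g(\hat V,V)\le C\eta$;
2. $|\Sigma^{-1/2}(\hat\mu-\mu)|\le C\eta$;
3. if $d\ge3$, then $HD_P(\hat\Sigma)\ge\frac12-C\eta$. The maximal depth is $\frac12$.

**Theorem 3 (exponential families).** Let $dP_\theta\propto e^{\langle\theta,T(x)\rangle}d\nu(x)$, where $\theta$ ranges over a compact convex set $\Omega\subset\mathbb R^D$ of diameter at most $\Delta$. Fix $L\ge1$. Suppose that, for all $\theta\in\Omega$, unit vectors $v$ and $a\ge0$,
$$\mathrm{Cov}_\theta(T)\succeq I/L,\qquad P_\theta\big(|\langle v,T-\mathbb E_\theta T\rangle|>a\big)\le2e^{-a/L}.$$
Suppose we can evaluate $T$, sample from each $P_\theta$, and project onto $\Omega$ in polynomial time. Put $\eta_D=\varepsilon+\sqrt{(D+\log(1/\delta))/n}$ and assume $\eta_D\le c_L$. From an $\varepsilon$-contaminated sample of $P_{\theta^*}$, $\theta^*\in\Omega$, one can compute $\hat\theta\in\Omega$ in time $\mathrm{poly}_L(n,D,\log(2+\Delta))$ such that, with probability at least $1-\delta$,
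$$|\hat\theta-\theta^*|+d_{TV}(P_{\hat\theta},P_{\theta^*})\le C_L\eta_D .$$

The two distributional conditions are those of [DKSS], where they are verified for zero-field Ising models under Dobrushin's condition.

**Scope.** Running time counts real arithmetic operations, elementary functions, eigendecompositions and Gaussian draws. Theorem 2 tolerates a small absolute fraction of outliers, and we do not claim an optimal breakdown point. For location and operator norm loss, depth estimators reach error $O(\varepsilon)$ with $n\asymp d/\varepsilon^2$, whereas we use $n\asymp d^2/\varepsilon^2$. There is statistical query evidence that efficient robust covariance estimation needs about $d^2$ samples even in operator norm [DKS].

### The idea

Existing filters down-weight suspicious points while removing at most about $\varepsilon$ of the inlier mass, since removing more creates bias. This restriction causes the logarithmic loss. We remove up to a small *constant* fraction of the inlier mass, using an explicit weight $e^{-z^\top Az}$. We apply the same weight to data simulated from the current fit, and subtract. The remaining bias is a small multiple of the current error, so it disappears under iteration.

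Correcting a weighted estimating equation under the model is classical [HRRS], and is also used for truncated samples [DGTZ]. The new point is that a suitable weight can be found in polynomial time, with dimension-free constants and the optimal sample size (Lemma 2 and Proposition 3). Iterative refinement is also used in [DKSS].

### Notation

Write $Pf=\int f\,dP$. A law on $\mathbb R^D$ is **$L$-subexponential**, with $L\ge1$, if $P(|\langle v,z\rangle|>a)\le2e^{-a/L}$ for all unit $v$ and all $a\ge0$.

Put $\chi_p(P|P_0)=\|dP/dP_0-1\|_{L^p(P_0)}$. By Jensen's inequality, $\chi_p$ does not increase when the same map, possibly randomized, is applied to both laws. By Cauchy–Schwarz,
$$|(P-P_0)f|\le\chi_2(P|P_0)\,\|f\|_{L^2(P_0)},\qquad \chi_2(P|P_0)\le1\ \Rightarrow\ PB\le\sqrt{2P_0B}.\tag{1}$$
In particular, if $\chi_2(P|P_0)\le1$ and $P_0$ is $L$-subexponential, then $P$ is $2L$-subexponential.

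## 2. A one-sided inequality for contaminated samples

Call a list of $n$ points **$\eta$-typical** for a law $P$ and a class of sets $\mathcal B$ if it contains $m\ge(1-\eta)n$ inliers whose empirical law $P_m$ satisfies
$$|P_mB-PB|\le\eta\,(PB+\eta)^{1/3}\qquad(B\in\mathcal B).\tag{2}$$
Let $Q$ denote the empirical law of the whole list. For $\eta\le1$, typicality implies $|P_mB-PB|\le2\eta$ and $|QB-PB|\le3\eta$. Unless specified otherwise, $\mathcal B$ consists of the Boolean combinations of four halfspaces.

**Lemma 1.** Suppose $\mathcal B$ has VC dimension at most $k$, with $k\ge1$, and $\varepsilon\le1/2$. Put $\gamma=\sqrt{(k+\log(1/\delta))/n}$. An $\varepsilon$-contaminated sample is $(\varepsilon+C\gamma)$-typical with probability at least $1-\delta$.

*Proof.* We use the theorem of Li, Long and Srinivasan [LLS]. For $a,p,\delta'\in(0,1/2]$ and
$$m\ge C\,\frac{k\log(1/p)+\log(1/\delta')}{a^2p},$$
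it gives $|P_mB-PB|\le a(PB+p)$ for all $B\in\mathcal B$, with probability at least $1-\delta'$.

We may assume $\gamma$ is small. For $1\le j\le\lceil\log_2(1/\gamma)\rceil$, apply this theorem with $p=2^{-j}$, $\delta'=2^{-j}\delta$ and $a=C\gamma\sqrt{j/p}\le1/2$. Given $B$, choose $j$ with $(PB+\gamma)/4\le p\le PB+\gamma$. The deviation is then at most $C\gamma\sqrt{jp}\le C'\gamma p^{1/3}$. ∎

For $A\succeq0$, put $w_A(z)=\exp(-z^\top Az)$. The next lemma says that $Q-P$ behaves almost like a positive measure of small mass.

**Lemma 2.** Let $P$ be $L$-subexponential and let the list be $\eta$-typical for $P$, with $\eta\le1/2$. For all $A\succeq0$ with $\operatorname{tr}A\le1$, all unit $v$ and all $s\in\mathbb R$,
$$|(Q-P)w_A|\le C_L\eta,\qquad (Q-P)\big[w_A\,(\langle v,z\rangle-s)^2\big]\ge-C_L\eta\,(1+s^2).\tag{3}$$

*Proof.* Put $\ell=(\langle v,z\rangle-s)/\sqrt{1+s^2}$, so that $|\ell|\le1+|\langle v,z\rangle|$. Let $y=\langle u,z\rangle$ for a unit vector $u$, and let $\omega\ge0$. Set
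$$U=2L\log(1/\eta),\qquad \bar y=\min(|y|,U),\qquad \bar\ell=\min(|\ell|,U).$$
Then
$$\cos(\omega\bar y)\,\bar\ell^{\,2}=\Big(1-\int_0^U\omega\sin(\omega a)\mathbf 1_{|y|>a}\,da\Big)\int_0^U2b\,\mathbf 1_{|\ell|>b}\,db .$$
The sets $\{|\ell|>b\}$ and $\{|y|>a,\ |\ell|>b\}$ belong to $\mathcal B$. Their probabilities are at most $2e^{-(b-1)/L}$ and $4e^{-(a+b)/(2L)}$. Integrating (2) gives
$$\big|(P_m-P)[\cos(\omega\bar y)\bar\ell^{\,2}]\big|\le C_L(1+\omega)(\eta+U^3\eta^{4/3})\le C_L(1+\omega)\eta.$$
Replacing $\bar y$ by $y$ costs at most $2U^2(P_m+P)(|y|>U)\le CU^2\eta^{4/3}\le C_L\eta$.

Now $w_A(z)=\mathbb E\cos\langle g,z\rangle$ for $g\sim N(0,2A)$, and $\mathbb E|g|\le\sqrt2$. Averaging over $g=\omega u$ gives
$$\big|(P_m-P)[w_A\bar\ell^{\,2}]\big|\le C_L\eta .$$
The same argument without the factor $\bar\ell^{\,2}$ gives $|(P_m-P)w_A|\le C_L\eta$. Since $|(Q-P_m)w_A|\le\eta$, the first claim follows.

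The tail bound gives $P\ell^2\le C_L$ and $P[\ell^2-\bar\ell^{\,2}]\le C_L\eta$. No inlier has been deleted, so
$$Q[w_A\ell^2]\ge(1-\eta)P_m[w_A\bar\ell^{\,2}]\ge P[w_A\ell^2]-C_L\eta .\qquad∎$$

## 3. The refinement step

**Proposition 3.** Fix $L\ge1$ and $\alpha\in(0,1)$. There are a constant $M=M(L,\alpha)$ and an algorithm REFINE with the following properties. Its input is a list of $n$ points in $\mathbb R^D$, a sampler for a law $P_0$, and $\rho\in(0,1]$. It always runs in time $\mathrm{poly}(n,D,1/\rho,\log(1/\delta'))$.

Suppose that $P_0$ is $L$-subexponential, the list is $\eta$-typical for $P$, and
$$\chi_2(P|P_0)\le\rho,\qquad \rho\ge M\eta .$$
Then, with probability at least $1-\delta'$, the output is within $\alpha\rho$ of the difference of means $(P-P_0)z$.

*Proof.* Choose $\kappa=CL\ge1$ so that $\|\langle v,z\rangle\|_{L^4(P_0)}\le\kappa$ for unit $v$. Choose $\tau\in(0,1/4)$ with $\kappa(2\tau\kappa^2)^{1/4}\le\alpha/3$. Set
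$$K=8/\tau,\qquad h=\rho\tau^2/D^2,\qquad N(A)=(Q-P_0)[w_A\,zz^\top].$$

The algorithm is:

1. Start with $A=\tau I/D$.
2. Compute a symmetric matrix $\hat N$ with $\|\hat N-N(A)\|\le\rho$. If its top eigenvalue exceeds $(K+1)\rho$, take a unit top eigenvector $v$, replace $A$ by $A+hvv^\top$, and repeat. Allow at most $\lfloor\tau/h\rfloor+1$ updates.
3. Output $(Q-P_0)[w_Az]$, computed to accuracy $\alpha\rho/3$.

Since $A\succeq\tau I/D$, we have $w_A|z|^2\le D/\tau$ and $w_A|z|^4\le(D/\tau)^2$. By Hoeffding's inequality, polynomially many fresh draws from $P_0$ give all the required accuracies with probability $1-\delta'$. Assume that they do.

By (1), $P$ is $2L$-subexponential. Thus (3) holds with a bound $\eta'=C_{2L}\eta$ in place of $C_L\eta$. Put $K'=K+3+\kappa^2$, and choose $M$ so that
$$\eta'\le\alpha^2\rho/(18K').$$

*The trace stays small.* Let $\phi(A)=(Q-P_0)w_A$. By (1) and (3), $|\phi(A)|\le2\rho$ whenever $\operatorname{tr}A\le1$. This covers every iterate, because $\operatorname{tr}A\le2\tau+h\le1$.

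At an update, put $t=\langle v,z\rangle$. The inequalities $x-x^2/2\le1-e^{-x}\le x$, valid for $x\ge0$, give
$$\phi(A)-\phi(A+hvv^\top)\ge h\,v^\top N(A)v-\tfrac{h^2}{2}Q[w_At^4]\ge hK\rho-\tfrac12h\rho\ge\tfrac12hK\rho .$$
After $k$ updates, therefore, $khK\rho/2\le4\rho$, that is, $kh\le\tau$. The cap on updates is never reached, and at termination
$$\operatorname{tr}A\le2\tau,\qquad N(A)\preceq(K+2)\rho I .$$

*The outliers have little effect.* Fix a unit vector $v$. Write $t=\langle v,z\rangle$, $w=w_A$ and $\Lambda=Q-P$. By (1),
$$\Lambda[wt^2]=v^\top N(A)v-(P-P_0)[wt^2]\le(K+2+\kappa^2)\rho .$$
Expanding the square in (3) gives, for every real $s$,
$$2s\,\Lambda[wt]\le\Lambda[wt^2]+s^2\Lambda w+\eta'(1+s^2)\le K'\rho+2\eta's^2 .$$
Optimizing over $s$ yields $|\Lambda[wt]|\le\sqrt{2K'\rho\eta'}\le\alpha\rho/3$.

*The weighting has little effect.* Since $(1-w)^4\le1-w\le z^\top Az$,
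$$|(P-P_0)[(1-w)t]|\le\rho\,\|1-w\|_{L^4(P_0)}\|t\|_{L^4(P_0)}\le\rho\,\kappa(2\tau\kappa^2)^{1/4}\le\alpha\rho/3 .$$

Finally,
$$(Q-P_0)[wt]-(P-P_0)t=\Lambda[wt]-(P-P_0)[(1-w)t].$$
Take the supremum over $v$ and add the simulation error. ∎

All our calls will have $1/\rho\le Cn$. We choose the simulation sizes so that their total failure probability is at most $e^{-n}$. This is less than $\delta$ in the range of Theorems 2 and 3.

The next observation removes the need to know $\eta$.

**Lemma 4.** Let $r_k=q^kr_0$ with $0<q<1$, and let $x_k,x^*$ lie in a metric space. Suppose that:

- $\operatorname{dist}(x_0,x^*)\le r_0$, and $\operatorname{dist}(x_{k+1},x_k)\le r_k$ for all $k$;
- if $r_k\ge t$ and $\operatorname{dist}(x_k,x^*)\le r_k$, then $\operatorname{dist}(x_{k+1},x^*)\le r_{k+1}$.

Then $\operatorname{dist}(x_k,x^*)\le2t/(1-q)$ whenever $r_k<t$.

*Proof.* At the first index with $r_k<t$, the error is below $t$. All later moves total at most $t/(1-q)$. ∎

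We enforce the bound on moves with $\operatorname{clip}_r$, the projection onto the ball of radius $r$ about 0. It does not increase the distance to any point of that ball.

## 4. Rough estimates and exponential families

To start the iteration we need a small constant error. The two lemmas below are versions of standard tools. The first uses Gaussian rounding and minimax, as in [DL, DKP]. The second is the filter of [DKK16].

We use one elementary fact:

**(F)** If a mixture $(1-p)\nu_1+p\nu_2$ has covariance $\preceq\sigma^2I$, then its mean is within $\sigma\sqrt{p/(1-p)}$ of the mean of $\nu_1$.

**Lemma 5.** Let $\mathrm{Cov}(P)\preceq\sigma^2I$ and $\beta\le1/100$. Let $z_1,\dots,z_n$ be $\eta$-typical for $P$, with $\eta\le\beta/64$. There is a set $G$ of at least $(1-\beta)n$ inliers such that
$$\operatorname{avg}_G\,(z_i-Pz)(z_i-Pz)^\top\preceq32\sigma^2I,\qquad|\operatorname{avg}_Gz_i-Pz|\le C\sigma\sqrt\beta .$$

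*Proof.* Assume $Pz=0$ and $\sigma=1$, and put $\lambda=32/\beta$. Integrating tail probabilities gives, for every vector $g$,
$$P_m\min(\langle g,z\rangle^2,\lambda)\le|g|^2+2\eta\lambda\le|g|^2+1 .$$
Let $H\succeq0$ have trace 1, and take $g\sim N(0,H)$. For each $z$, we have $\langle g,z\rangle^2\ge z^\top Hz$ with probability at least $1/4$. Hence $P_m\min(z^\top Hz,\lambda)\le8$.

Discarding the inliers with $z^\top Hz>\lambda$ gives weights $b\in[0,1]^m$ with
$$\operatorname{avg}b_i\ge1-\beta/4,\qquad \operatorname{avg}\,b_iz_i^\top Hz_i\le8 .$$
By the minimax theorem, one such $b$ works for all $H$. The set $G=\{i:b_i\ge1/2\}$ omits at most $\beta m/2$ inliers and satisfies the first claim.

For a unit vector $v$, the distribution functions of $\langle v,z\rangle$ over $G$ and under $P$ differ by at most $\beta$. After clipping at $\pm\beta^{-1/2}$, the two means differ by at most $2\sqrt\beta$. The second moment bounds show that clipping changes them by at most $33\sqrt\beta$ in total. ∎

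Given $G\subset\{1,\dots,n\}$, call weights $a\in[0,1]^n$ **valid** if $\sum_G(1-a_i)\le\sum_{G^c}(1-a_i)$. The all-ones vector is valid.

**Lemma 6.** Let $|G|\ge(1-\beta)n$ with $\beta\le1/100$, and let $a$ be valid. Suppose the points $z_i$, $i\in G$, have mean $\bar z_G$ and covariance $\preceq\sigma^2I$. Let $\bar z_a$ be the $a$-weighted mean of all the points. Let $\lambda,v$ be the top eigenvalue and a unit top eigenvector of their $a$-weighted covariance.

1. The $a$-weighted mean over $G$ is within $\sigma\sqrt{2\beta}$ of $\bar z_G$, and $|\bar z_a-\bar z_G|\le\sqrt{2\beta}(\sigma+\sqrt\lambda)$.
2. Suppose $\lambda>10\sigma^2$, and put $s_i=\langle v,z_i-\bar z_a\rangle^2$. The weights $a_i(1-s_i/\max_{j:a_j>0}s_j)$ are valid and have smaller support.

*Proof.* Validity shows that $G$ has lost mass at most $\beta n$, so it retains mass at least $(1-2\beta)n$. Its complement has mass at most $\beta n$. Two applications of (F) give part 1.

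If $\lambda>10\sigma^2$, part 1 gives
$$\sum_Ga_is_i\le n\big(\sigma^2+4\beta(\sigma^2+\lambda)\big)\le0.15\,n\lambda,\qquad \sum_ia_is_i\ge0.98\,n\lambda .$$
So the update removes more mass outside $G$ than inside $G$. ∎

*Running the filter* means starting with all weights equal to 1 and applying part 2 until $\lambda\le10\sigma^2$. This takes at most $n$ rounds and ends with $|\bar z_a-\bar z_G|\le C\sigma\sqrt\beta$. The points $z_i$ may change between rounds, provided the covariance bound on $G$ holds in each round.

**Proof of Theorem 3.** Constants here may depend on $L$. By Lemma 1, we may assume that the list $T(X_i)$ is $C\eta_D$-typical for the law of $T$ under $P_{\theta^*}$.

Put $\psi(\theta)=\mathbb E_\theta T$ and $L'=4L^2$. The Jacobian of $\psi$ is $\mathrm{Cov}_\theta(T)$. Integrating along a segment gives
$$\psi(\theta^*)-\psi(\theta)=J(\theta^*-\theta),\qquad I/L\preceq J\preceq L'I .$$
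Suppose $|\theta-\theta^*|\le r$ and $\hat\psi$ estimates this difference within $r/(2L)$. Then the update
$$\theta\leftarrow\Pi_\Omega\big(\theta+\operatorname{clip}_r(\hat\psi/L')\big)$$
has error at most $qr$, where $q=1-1/(2LL')$. It always moves $\theta$ by at most $r$. It remains to construct $\hat\psi$.

Put $f=\langle\theta^*-\theta,T-\psi(\theta)\rangle$. For $r$ below a small constant $r_*$, Jensen's inequality and the tail bound give
$$1+\chi_2(P_{\theta^*}|P_\theta)^2=\frac{P_\theta e^{2f}}{(P_\theta e^f)^2}\le P_\theta e^{2f}\le1+C_0^2r^2 .$$
Choose $r_*$ so that also $C_0r_*\le1$. Using Lemma 5 with a small constant $\beta$, run the filter once to obtain $b$ with $|b-\psi(\theta^*)|\le r_*/(4L)$.

- If $r>r_*$, estimate $\psi(\theta)$ within $r_*/(4L)$ by simulation, using coordinatewise medians of means. Subtract this estimate from $b$.
- If $r\le r_*$, then $|b-\psi(\theta)|\le C$, so the law $P_0$ of $T-b$ under $P_\theta$ is $C$-subexponential. Apply REFINE to the list $T(X_i)-b$, with $\rho=C_0r$ and $\alpha\le1/(2LC_0)$. It gives the required estimate whenever $r\ge C\eta_D$.

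Start anywhere in $\Omega$ with $r_0=\Delta$, and stop when $r_k<1/n$. Lemma 4 gives $|\hat\theta-\theta^*|\le C\eta_D$. The bound on $\chi_2$ gives the total variation bound. ∎

## 5. Elliptical laws: proof of Theorem 2

### 5.1 Preliminaries

Write $\operatorname{sgn}x=x/|x|$, with $\operatorname{sgn}0=e_1$. Let $u$ be uniform on the unit sphere, and let $g\sim N(0,I_d)$. For a unit vector $y$, put
$$T(y)=d\,yy^\top-I .$$
We regard $T(y)$ as a vector in the space of traceless symmetric matrices, with the Frobenius inner product. For $B$ in this space,
$$\mathbb E\,T(u)=0,\qquad\mathbb E\langle B,T(u)\rangle^2=\tfrac{2d}{d+2}\|B\|_F^2 .\tag{4}$$
Both $\sqrt d\,u$ and $T(u)$ are $C$-subexponential. For $T(u)$, this follows from $\langle B,T(\operatorname{sgn}g)\rangle=\mathbb E[g^\top Bg\mid\operatorname{sgn}g]$ and the Gaussian moment bound
$$\|q(g)\|_p\le(p-1)\|q(g)\|_2\qquad(\deg q\le2,\ p\ge2).\tag{5}$$
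Also, $\Pr(\sqrt d\,|u_1|\ge c_1)\ge3/4$ for an absolute constant $c_1>0$.

**Lemma 7.** Let $\Theta$ be symmetric and $r=|b|+\|\Theta\|_F\le c$. The density $f$ of $N(b,e^\Theta)$ with respect to $N(0,I)$ satisfies
$$\big\|f(g)-1-\langle b,g\rangle-\tfrac12(g^\top\Theta g-\operatorname{tr}\Theta)\big\|_4\le Cr^2,\qquad\|f(g)-1\|_4\le Cr .$$

*Proof.* Put $q=\log f$ and $q_1=\langle b,g\rangle+\frac12(g^\top\Theta g-\operatorname{tr}\Theta)$. Then
$$q-q_1=\tfrac12g^\top(I-e^{-\Theta}-\Theta)g+b^\top(e^{-\Theta}-I)g-\tfrac12b^\top e^{-\Theta}b .$$
The first matrix has trace norm at most $Cr^2$. Hence $\|q-q_1\|_4\le Cr^2$ and $\|q\|_4\le Cr$. By (5), $\|e^q-1-q\|_4\le\sum_{k\ge2}(Ckr)^k/k!\le Cr^2$. ∎

As in [T, D, N], we estimate shape from the directions of differences. Pair the observations uniformly at random and form the differences $\xi_i$, replacing any zero difference by $e_1$. At most $\varepsilon n$ pairs contain an outlier, and the induced pairing of the inliers is independent of their values. Given the pairing, the $\xi_i$ therefore form a $3\varepsilon$-contaminated sample from the law of $\xi=X-X'$. For this law, $\operatorname{sgn}(V^{-1/2}\xi)$ is uniform.

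Also draw independent standard Gaussian vectors $g_1,\dots,g_n$.

Call $\{q>0\}$ a *quadric* when $\deg q\le2$. In $\mathbb R^d$ or $\mathbb R^{2d}$, Boolean combinations of at most twelve quadrics have VC dimension $O(d^2)$. Enlarge $\eta$ by a constant factor. By Lemma 1, the following event has probability at least $1-\delta/2$:

**(E)** Each of the lists $(X_i)$, $(\xi_i)$ and $((X_i,g_i))$ is $\eta$-typical for its inlier law and this class of sets. Any $d$ inliers among the $\xi_i$ are linearly independent.

We work on (E). For every feature map used below, the preimage of a halfspace is a Boolean combination of at most three quadrics. All the resulting feature lists are therefore $\eta$-typical simultaneously, even when the parameters of the map depend on the data.

### 5.2 A rough estimate of shape

**Lemma 8.** For every $r_0>0$ there is $c>0$ with the following property. If $\eta\le c$, we can compute in polynomial time a matrix $W$ with $|\det W|=1$ and $\|\log(WVW^\top)\|_F\le r_0$.

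*Proof.* In this proof, $n$ is the number of differences. It suffices to make some scalar multiple of $WVW^\top$ close to $I$ in Frobenius norm. Normalizing the determinant then replaces its logarithm by the traceless part.

**Step 1: put the directions in isotropic position.** We use the frame scaling theorem of Dadush and Ramachandran [DR]. Given $n'$ vectors $\xi_i$ spanning $\mathbb R^d$ and a precision $\zeta>0$, their deterministic algorithm uses $\mathrm{poly}(n',d,\log(1/\zeta))$ operations and returns one of the following:

- a subset $J$ with $|J|>(n'/d)\operatorname{rank}\{\xi_i:i\in J\}$;
- numbers $b_i>0$ such that $W=(\sum b_i\xi_i\xi_i^\top)^{-1/2}$ satisfies $\sum_i(b_i|W\xi_i|^2-d/n')^2\le\zeta^2$.

If the vectors do not span, the whole list is a subset of the first kind.

Take $\zeta=n^{-2}$. Whenever a subset $J$ is returned, delete it and repeat. Its rank $k$ is less than $d$, so it contains at most $k$ inliers. While $n'\ge2d$, we have $|J|>2k$. By induction, each deletion removes more outliers than inliers, and at most $2\eta n$ points are deleted in total.

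We end with a matrix $W$ such that the retained directions $y_i=\operatorname{sgn}(W\xi_i)$ satisfy
$$\|\operatorname{avg}T(y_i)\|_F\le1/n .\tag{6}$$
The frequency of any quadric among the retained points is within $5\eta$ of its probability.

Let $F$ be the positive multiple of $WV^{1/2}$ for which $S=F^\top F$ has trace $d$. With $u_i=\operatorname{sgn}(V^{-1/2}\xi_i)$, we have $y_i=\operatorname{sgn}(Fu_i)$.

We claim that $\|S\|\le C$. Let $v,v'$ be top left and right singular vectors of $F$. By (6) and Markov's inequality,
$$\Pr\big(\langle v,\operatorname{sgn}Fu\rangle^2>16/d\big)\le1/8+5\eta<1/2 .$$
On the other hand, with probability at least $1/2$ we have both $d\langle v',u\rangle^2\ge c_1^2$ and $u^\top Su\le4$. On that event, $\langle v,\operatorname{sgn}Fu\rangle^2\ge c_1^2\|S\|/(4d)$. Thus $\|S\|\le64/c_1^2$.

We now choose a small $\beta$ depending on $r_0$, then a large $d_0$ depending on $\beta$, and finally a small $c$.

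**Step 2: the case $d<d_0$.** Since $\|T\|_F\le d$, (6) and the bound on frequencies give
$$\|\mathbb E\,T(\operatorname{sgn}Fu)\|_F\le1/n+10d\eta .$$
The map $F\mapsto\mathbb E\,T(\operatorname{sgn}Fu)$ is continuous on the compact set $\{\|F\|_F^2=d\}$. It vanishes only when $FF^\top=I$. To see this, take $F$ diagonal with $F_{11}>F_{22}\ge0$. Exchanging $u_1$ and $u_2$ shows that $\mathbb E(\operatorname{sgn}Fu)_1^2>\mathbb E(\operatorname{sgn}Fu)_2^2$.

There are only finitely many $d<d_0$. So for small enough $c$, the matrix $FF^\top$ is as close to $I$ as required.

**Step 3: the case $d\ge d_0$.** Apply Lemma 5 to the features $T(u_i)$, obtaining a set $G_0$. Put
$$s_i=u_i^\top Su_i=1+\langle S,T(u_i)\rangle/d .$$
Then
$$\operatorname{avg}_{G_0}(s_i-1)^2\le64\|S\|_F^2/d^2\le C/d\le\beta/4 .$$
Let $G$ consist of the retained indices in $G_0$ with $s_i\ge1/2$. It has at least $(1-3\beta)n$ elements. Lemma 5 and (F) give $\|\operatorname{avg}_GT(u_i)\|_F\le C\sqrt\beta$.

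Put $x_i=\sqrt d\,y_i$ and $\tilde x_i=\sqrt{d/s_i}\,u_i$, so that $x_i=F\tilde x_i$. For symmetric $B$, let $\tilde B=B-(\operatorname{tr}B/d)S$. This matrix is traceless, satisfies $\|\tilde B\|_F\le C\|B\|_F$, and gives
$$\langle B,\tilde x_i\tilde x_i^\top-I\rangle=\langle\tilde B,T(u_i)\rangle/s_i .$$
On $G$ we have $1/s_i\le2$ and $|1/s_i-1|\le2|s_i-1|$. Using Cauchy–Schwarz for the second bound, we get
$$\operatorname{avg}_G\langle B,\tilde x_i\tilde x_i^\top-I\rangle^2\le C_1\|B\|_F^2,\qquad\|\operatorname{avg}_G\tilde x_i\tilde x_i^\top-I\|_F\le C\sqrt\beta .\tag{7}$$
These constants do not depend on $\beta$.

Run the filter on the retained indices, with $\sigma^2=4C_1$ and with $3\beta$ in place of $\beta$. In each round use the features
$$z_i=\Gamma_a^{-1/2}x_ix_i^\top\Gamma_a^{-1/2},\qquad\Gamma_a=\frac{\sum a_ix_ix_i^\top}{\sum a_i}.$$

We check the covariance hypothesis. For valid $a$, Lemma 6 and (7) show that the $a$-weighted mean of $\tilde x_i\tilde x_i^\top$ over $G$ is within $C\sqrt\beta$ of $I$. The set $G$ carries at least a fraction $1-6\beta$ of the weight. Hence $\Gamma_a\succeq FF^\top/2$, so $H=\Gamma_a^{-1/2}F$ satisfies $\|H\|^2\le2$. Since $z_i=H\tilde x_i\tilde x_i^\top H^\top$, (7) bounds the covariance of the $z_i$ over $G$ by $4C_1I$.

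We always have $\bar z_a=I$. When the filter stops, Lemma 6 and (7) therefore give $\|HH^\top-I\|_F\le C\sqrt\beta$. Replacing $W$ by $\Gamma_a^{-1/2}W$ finishes the proof. ∎

### 5.3 Refining the shape

Given $W$ with $|\det W|=1$, put $\hat V=(W^\top W)^{-1}$ and $\Theta=\log(WVW^\top)$. Then $\Theta$ is traceless and $d_g(\hat V,V)=\|\Theta\|_F$. Suppose $\|\Theta\|_F\le r\le r_0$.

The vector $\operatorname{sgn}(W\xi)$ has the law of $\operatorname{sgn}(e^{\Theta/2}g)$. Let $P_\Theta$ be the law of $T(\operatorname{sgn}W\xi)$, and let $P_0$ be the law of $T(u)$. By Lemma 7, $\chi_2(P_\Theta|P_0)\le C_0r$. By Lemma 7 and (4), the mean of $P_\Theta$ is
$$\tfrac12\mathbb E\big[(g^\top\Theta g)\,T(\operatorname{sgn}g)\big]+O(r^2)=\tfrac d{d+2}\Theta+O(r^2),$$
with the error measured in Frobenius norm.

Apply REFINE to the list $T(\operatorname{sgn}W\xi_i)$, with $\rho=C_0r$ and $\alpha=1/(8C_0)$. Multiply the output by $(d+2)/d$, apply $\operatorname{clip}_r$, and call the result $\hat\Theta$. If $r\ge C\eta$, then
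$$\|\hat\Theta-\Theta\|_F\le r/4+Cr^2 .$$

Replace $W$ by $e^{-\hat\Theta/2}W$. This always moves $\hat V$ by geodesic distance $\|\hat\Theta\|_F\le r$. The new value of $\Theta$ is
$$\log\big(e^{-\hat\Theta/2}e^\Theta e^{-\hat\Theta/2}\big)=\Theta-\hat\Theta+O(r^2).$$
When $r\ge C\eta$, its norm is at most $r/2$, provided $r_0$ is a small absolute constant.

Start from Lemma 8 and halve $r$ until $r<1/n$. Lemma 4 gives $\|\Theta\|_F\le C\eta$. This proves part 1 of Theorem 2.

### 5.4 Location

The radial law is unknown, so we again use only directions. We add Gaussian noise to make their law depend smoothly on the centre, and we reduce the noise as the error decreases.

Keep the final $W$ and $\Theta$. Put
$$B=e^{\Theta/2},\qquad \sigma=(\det\Sigma)^{1/(2d)},\qquad x^*=W\mu,\qquad x_i=WX_i .$$
Then $WX-x^*$ has the law of $\sigma BZ$, and $\|B\|,\|B^{-1}\|\le2$.

**Initialization.** Among closed balls centred at data points $x_i$ and containing at least $n/8$ of them, take a smallest one. Call its centre $\hat x_0$ and its radius $R$. We claim that
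$$0<R\le C\sigma\sqrt d,\qquad|\hat x_0-x^*|\le15R,\qquad\Pr(|\sigma BZ|\le16R)\ge1/10 .\tag{8}$$

Since $\Pr(|Z_1|\le1)=1/2$, the definition of $c_1$ gives $\Pr(|Z|\le\sqrt d/c_1)\ge1/4$. So at least $n/8$ data points lie within $2\sigma\sqrt d/c_1$ of $x^*$. This gives the upper bound on $R$.

The chosen ball has probability at least $1/8-3\eta\ge1/10$. In particular $R>0$, because $Z$ has no atoms. It follows that $\sigma Z$ gives mass at least $1/10$ to the ball of radius $2R$ about $B^{-1}(\hat x_0-x^*)$. If $|\hat x_0-x^*|>15R$, this ball has eleven disjoint rotated copies, which is impossible. The last claim of (8) follows from the triangle inequality.

**The law of the directions.** For $s\ge R/\sqrt d$ and $\theta\in\mathbb R^d$, put
$$\zeta=\sigma BZ/s+g+\theta,\qquad y=\operatorname{sgn}\zeta .$$
Let $P^\theta$ be the law of $\sqrt d\,y$, with mean $\psi(\theta)$. Let $P_0$ be the law of $\sqrt d\,u$. We show that there are absolute constants $\rho_1,C_2,c_3,C_3$, with $2C_2\rho_1\le1$, such that for $|\theta|\le\rho_1$,
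$$\chi_2(P^\theta|P_0)\le C_2(|\theta|+\eta),\qquad c_3I\preceq\nabla\psi(\theta)\preceq C_3I .\tag{9}$$

For the first bound, write $y=\operatorname{sgn}\big(B(\sigma Z/s+g')\big)$, where $g'\sim N(B^{-1}\theta,e^{-\Theta})$. If $g'$ is replaced by a standard Gaussian, then $\sigma Z/s+g'$ becomes rotation invariant, and $P^\theta$ becomes the law $\nu$ of $\sqrt d\operatorname{sgn}(Bu)$. Lemma 7 therefore gives
$$\chi_4(P^\theta|\nu)\le C(|\theta|+\eta),\qquad\chi_4(\nu|P_0)\le C\eta .$$
With $f=d\nu/dP_0$, the triangle inequality and Cauchy–Schwarz give
$$\chi_2(P^\theta|P_0)\le\chi_2(\nu|P_0)+(P_0f^3)^{1/4}\chi_4(P^\theta|\nu)\le C_2(|\theta|+\eta).$$
Taking $\eta\le\rho_1$ makes this at most 1.

For the second bound, note that the derivative of $\operatorname{sgn}$ is locally integrable when $d\ge2$. We may therefore differentiate its Gaussian convolution:
$$\nabla\psi(\theta)=\sqrt d\ \mathbb E\,\frac{I-yy^\top}{|\zeta|}.$$
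Let $v$ be a unit vector. Gaussian integration by parts gives
$$v^\top\nabla\psi(\theta)\,v=\mathbb E\big[\langle v,\sqrt d\,y\rangle\langle v,g\rangle\big]\le C_3,$$
because $P^\theta$ is $C$-subexponential by (1).

By (8) and $\Pr(|g|\le2\sqrt d)\ge3/4$, we have $|\zeta|\le19\sqrt d$ with probability at least $3/40$. Also, $\Pr(u_1^2>1-c')\to0$ as $c'\to0$, uniformly in $d\ge2$. By (1), there is thus an absolute $c'>0$ with $\Pr(\langle v,y\rangle^2>1-c')\le1/40$. Hence $v^\top\nabla\psi(\theta)\,v\ge c'/380$. This proves (9).

By central symmetry, $\psi(0)=0$. So $\psi(\theta)=J\theta$ for a symmetric matrix $J$ with $c_3I\preceq J\preceq C_3I$.

**Iteration.** Suppose $|\hat x-x^*|\le r$. Set
$$s=\max(r/\rho_1,\ R/\sqrt d),\qquad\theta=(x^*-\hat x)/s .$$
By (E), the list $\sqrt d\operatorname{sgn}\big((x_i-\hat x)/s+g_i\big)$ is $\eta$-typical for $P^\theta$. Apply REFINE to it with $\rho=2C_2r/s$ and $\alpha=c_3/(4C_2)$. Call the output $\hat\psi$, and update
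$$\hat x\leftarrow\hat x+\operatorname{clip}_r(s\hat\psi/C_3).$$

Since $r/s=\min(\rho_1,r\sqrt d/R)$, Proposition 3 applies whenever $r\ge C\eta R/\sqrt d$. It gives $s|\hat\psi-\psi(\theta)|\le c_3r/2$. The ideal step $s\psi(\theta)/C_3$ has length at most $r$, and leaves error at most $(1-c_3/C_3)r$. The actual new error is therefore at most $qr$, where $q=1-c_3/(2C_3)$.

Start with $\hat x_0$ and $r=15R$, and stop when $r<R/(n\sqrt d)$. This takes $O(\log(nd))$ steps. By Lemma 4 and (8),
$$|\hat x-x^*|\le C\eta R/\sqrt d\le C\eta\sigma .$$
Thus $\hat\mu=W^{-1}\hat x$ satisfies part 2 of Theorem 2.

### 5.5 Scale and depth

Let $b$ be a median of the numbers $|e_1^\top(X_i-\hat\mu)|$, and put
$$\hat\Sigma=b^2\,\hat V/\hat V_{11}.$$
Write $t=b/\sqrt{\Sigma_{11}}$ and $H(x)=\Pr(|Z_1|\le x)$. By (E) and part 2, there is a number $a$ with $|a|\le C\eta$ such that
$$\big|\Pr(|Z_1+a|\le t)-\tfrac12\big|\le3\eta .\tag{10}$$
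In particular, $b>0$.

Let $d\ge3$. The density of $u_1$ is $c_d(1-x^2)^{(d-3)/2}$ on $[-1,1]$, with $c_d\le C\sqrt d$. It is symmetric and unimodal, and the density of $\log|u_1|$ is bounded by an absolute constant. Since $Z_1$ is a scale mixture of $u_1$, it is also symmetric and unimodal, and
$$|H(x)-H(x')|\le C|\log(x/x')|.\tag{11}$$

Unimodality and (10) give $H(t)\ge\frac12-3\eta$. If $t\le1$, then $H(t)\le\frac12$. If $t>1$, then (10) and (11) give
$$H(t)\le H(t-|a|)+C\eta\le\tfrac12+C\eta .$$
So $|H(t)-\frac12|\le C\eta$ in all cases.

By part 1, $\sqrt{v^\top\hat\Sigma v/v^\top\Sigma v}=te^{O(\eta)}$ uniformly in $v$. Using (11) again,
$$P\big(|v^\top(X-\mu)|\le\sqrt{v^\top\hat\Sigma v}\big)=H(te^{O(\eta)})=\tfrac12+O(\eta).$$
This proves part 3.

### 5.6 Affine equivariance

Scan the list and greedily select $d+1$ affinely independent observations. Apply the affine map that sends them to $0,e_1,\dots,e_d$, run the algorithm, and map the answer back.

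The transformed list does not change under invertible affine maps of the data. The estimator is therefore equivariant for every fixed random seed. The proof remains valid for this data-dependent change of coordinates, because both the event (E) and the conclusions are affine invariant. This completes the proof of Theorem 2. ∎

## 6. Gaussians: proof of Theorem 1

The bound is trivial unless $\eta\le c$. All loops have polynomial length on every input, and if a step is undefined we return the sample mean and covariance.

Write $\Gamma=\sigma_0^2V$, and take $\hat\mu,\hat V$ from Theorem 2. For a Gaussian, $\Sigma$ is an absolute constant times $\Gamma$. Lemma 7 therefore gives
$$d_{TV}\big(N(\hat\mu,\sigma_0^2\hat V),N(\mu,\Gamma)\big)\le C\eta .\tag{12}$$

Let $F_d$ be the chi-squared distribution function with $d$ degrees of freedom, and let $m_d\asymp d$ be its median. Define
$$\hat\sigma^2=\frac{\operatorname{median}_i\,(X_i-\hat\mu)^\top\hat V^{-1}(X_i-\hat\mu)}{m_d},\qquad\hat\Gamma=\hat\sigma^2\hat V .$$
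This estimator is affine equivariant. Ellipsoids are quadrics, so (E) and (12) give
$$\big|F_d(m_d\hat\sigma^2/\sigma_0^2)-\tfrac12\big|\le C\eta .$$
The chi-squared density is at least $c/\sqrt d$ within distance $c\sqrt d$ of $m_d$. Hence $|\hat\sigma^2/\sigma_0^2-1|\le C\eta/\sqrt d$.

It follows that $d_g(\hat\Gamma,\sigma_0^2\hat V)=\sqrt d\,|\log(\hat\sigma^2/\sigma_0^2)|\le C\eta$. Lemma 7 and (12) finish the proof. ∎
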